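\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,stmaryrd}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\wst}{w^{\mathrm{st}}}
\newcommand{\wkin}{w^{\mathrm{kin}}}
\newcommand{\ini}{^{\mathrm{in}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title[From Yang-Mills-Higgs to Euler-Maxwell]{From the Yang-Mills-Higgs equations to the Euler-Maxwell equation in the limit of many monopoles}
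\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a cold cloud of magnetic monopoles in $SU(2)$ Yang-Mills-Higgs theory, observed on space and time scales proportional to its topological charge, obeys the pressureless relativistic Euler-Maxwell system. The result holds for every positive Higgs coupling, for all speeds below that of light, and for as long as the limiting solution is smooth. The field equations are not regularized, and no uniqueness or spectral property of the monopole is assumed. The proof combines a modulated energy corrected by the Poynting vector with a virial argument that removes the internal stress of the monopoles.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background.}
A cold cloud of identical charges, moving in the field that it generates, is described by the pressureless relativistic Euler-Maxwell system
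\begin{equation}\tag{EM}\label{EM}
\begin{cases}
\partial_t\rho+\Div(\rho u)=0,\\
M(\partial_t+u\cdot\nabla)(\gamma u)=E+u\times B,\qquad \gamma=(1-|u|^2)^{-1/2},\\
\partial_tE-\curl B=-\rho u,\qquad \Div E=\rho,\\
\partial_tB+\curl E=0,\qquad \Div B=0,
\end{cases}
\end{equation}
whose initial data are subject to
\begin{equation}\tag{EM$\ini$}\label{EMin}
\rho\ini=\Div E\ini\geq0,\qquad \int_{\R^3}\rho\ini\dd x=1,\qquad \Div B\ini=0.
\end{equation}
Here $M>0$ is the mass per unit charge, and the equation for $u$ is imposed also where $\rho$ vanishes. This is the monokinetic case of the relativistic Vlasov-Maxwell system.

A microscopic derivation of \eqref{EM} must first say what a charged particle is, because the Lorentz force of a point charge on itself is undefined \cite{Spohn}. This difficulty is absent in electrostatics, where the monokinetic mean-field limit was proved by Duerinckx-Serfaty \cite[Appendix]{Serfaty20} and, with relativistic kinematics, by Ben-Porat \cite{BP-rel}. For the full Maxwell field, Golse \cite{Golse} treated $N$ smeared charges of fixed radius, and Lazarovici \cite{Lazarovici} treated rigid charges of radius $N^{-a}$ with $a<1/12$. These models are not Lorentz invariant, and the Lorentz force is built into them. A formal relativistic derivation from a modified electrodynamics is given in \cite{EK}.

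An older proposal, going back to Mie and Born, is that particles are lumps of a smooth nonlinear field, so that their law of motion follows from the field equations. Its standard realization in three space dimensions is the $SU(2)$ Yang-Mills-Higgs system
\begin{equation}\tag{YMH}\label{YMH}
\begin{cases}
\eps^2D^\mu\mathcal F_{\mu\nu}=[\Phi,D_\nu\Phi],\\
\eps^2D^\mu D_\mu\Phi=\lambda(|\Phi|^2-1)\Phi,
\end{cases}
\end{equation}
where $D_\mu=\partial_\mu+[A_\mu,\cdot]$ and $\mathcal F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu+[A_\mu,A_\nu]$. The unknowns $A_\mu,\Phi$ take values in $\mathfrak{su}(2)$, which we identify with $\R^3$ with its vector product $[\cdot,\cdot]$ and scalar product $\langle\cdot,\cdot\rangle$. Greek indices run from $0$ to $3$ and are raised with $g=\mathrm{diag}(-1,1,1,1)$. Latin indices run from $1$ to $3$. The coupling $\lambda>0$ is fixed throughout. The parameter $\eps$ only records the scale of observation: \eqref{YMH} is obtained from the case $\eps=1$ by the dilation $(t,x)\mapsto(\eps t,\eps x)$.

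The solitons of \eqref{YMH} are the magnetic monopoles of 't~Hooft \cite{tHooft} and Polyakov \cite{Polyakov}. Their radius, mass and charge are all of order $\eps$. Since Manton's formal computation \cite{Manton} they have been expected to move like charged point particles, with the roles of the electric and magnetic fields exchanged; see \cite{JT,MS}. On this picture, a cloud of $N\sim1/\eps$ monopoles should obey \eqref{EM}.

The closest rigorous result is due to Stuart \cite{Stuart}, who justified the geodesic approximation for a fixed number of slow monopoles in the Bogomolny regime $\lambda\approx0$. For the Klein-Gordon-Maxwell system, Long-Stuart \cite{LS} derived the Lorentz force on one weakly coupled soliton in an external field. In two dimensions, wave dynamics of finitely many vortices were derived in \cite{Jerrard-wave,GS}, and mean-field limits for parabolic and Schr\"odinger vortex dynamics in \cite{Serfaty17}. Jerrard \cite{Jerrard11} treated the relativistic motion of defects in semilinear wave equations by weighted energy estimates. Concentration of the static Yang-Mills-Higgs energy is studied in \cite{PPS}. We are not aware of an earlier derivation of a law of motion from \eqref{YMH} either at relativistic speeds or for an unbounded number of monopoles.

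\subsection{Main results}
We prove that \eqref{EM} is the limit of \eqref{YMH} as $\eps\to0$. To build in the exchange of electric and magnetic fields, we set
\[
\sE_i\coloneqq\tfrac\eps2\epsilon_{ijk}\mathcal F_{jk},\qquad \sB_i\coloneqq\eps\mathcal F_{0i},\qquad \sF\coloneqq(\sE,\sB),\qquad F_\eps=(E_\eps,B_\eps)\coloneqq\langle\Phi,\sF\rangle .
\]
The \emph{sources} $J=(J^0,\vec J\,)$ and $K=(K^0,\vec K)$ of a field $F=(E,B)$ are defined by
\begin{equation}\label{sources}
J^0=\Div E,\quad \vec J=\curl B-\partial_tE,\qquad K^0=\Div B,\quad \vec K=-\curl E-\partial_tB .
\end{equation}
They satisfy $\partial_\mu J^\mu=\partial_\mu K^\mu=0$. Write $D=(D_1,D_2,D_3)$. By the Bianchi identity and \eqref{YMH}, the sources of $F_\eps$ are
\begin{equation}\label{JK}
J_\eps=\big(D\Phi\cdot\sE,\ D\Phi\times\sB-\langle D_0\Phi,\sE\rangle\big),\qquad
K_\eps=\big(D\Phi\cdot\sB,\ -D\Phi\times\sE-\langle D_0\Phi,\sB\rangle\big).
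\end{equation}
Here and below, the $\mathfrak{su}(2)$ indices are contracted in products of two $\mathfrak{su}(2)$-valued vectors. The current $J_\eps$ is the monopole current, each unit of topological charge contributing $4\pi\eps$ to $\int J_\eps^0$. The current $K_\eps$ is that of the other kind of charge, carried by dyons and massive vector waves.

The Maxwell tensor of $F=(E,B)$ is the symmetric tensor
\[
\Theta^{00}[F]=\tfrac12(|E|^2+|B|^2),\qquad \Theta^{0j}[F]=(E\times B)_j,\qquad \Theta^{ij}[F]=\Theta^{00}[F]\delta_{ij}-E_iE_j-B_iB_j,
\]
and $\Theta[F,F']$ denotes the associated symmetric bilinear form. With $V(\Phi)=\frac\lambda4(1-|\Phi|^2)^2$, the energy-momentum tensor of \eqref{YMH} is
\begin{equation}\label{Teps}
T_\eps^{\mu\nu}\coloneqq\Theta^{\mu\nu}[\sF]+\langle D^\mu\Phi,D^\nu\Phi\rangle-g^{\mu\nu}\Big(\tfrac12\langle D^\alpha\Phi,D_\alpha\Phi\rangle+\eps^{-2}V(\Phi)\Big).
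\end{equation}
It satisfies $\partial_\mu T_\eps^{\mu\nu}=0$. We split the energy density as $T_\eps^{00}=\wst+\wkin$, where
\[
\wst\coloneqq\tfrac12|\sE|^2+\tfrac12|D\Phi|^2+\eps^{-2}V(\Phi),\qquad \wkin\coloneqq\tfrac12|\sB|^2+\tfrac12|D_0\Phi|^2 .
\]
The Cauchy-Schwarz inequality gives the algebraic bounds
\begin{equation}\label{DEC}
\max\big(|(T_\eps^{0j})_j|,\,|K_\eps^0|\big)\leq2\sqrt{\wst\wkin}\leq T_\eps^{00},\qquad
|T_\eps^{\mu\nu}|,\ |J_\eps^\mu|,\ |K_\eps^\mu|\leq T_\eps^{00}.
\end{equation}

A \emph{static pair} is a smooth pair $(A_j,\Phi)$ on a domain of $\R^3$, not required to solve any equation. The quantities $\sE$, $\wst$ and $J_\eps^0$ make sense for static pairs. From now on, the constant $M$ in \eqref{EM} is the least energy per unit charge,
\begin{equation}\label{mass}
M\coloneqq\inf\frac{\int_{\R^3}\wst\dd x}{\big|\int_{\R^3}J_\eps^0\dd x\big|},
\end{equation}
the infimum being taken over static pairs on $\R^3$ with finite energy and nonzero charge. By scaling, $M$ depends only on $\lambda$. Since $|J^0_\eps|\leq\wst$, we have $M\geq1$. To a solution of \eqref{EM} we attach
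\[
F=(E,B),\qquad U=\gamma(1,u),\qquad J=\rho(1,u),\qquad T^{\mu\nu}=M\rho\gamma^{-1}U^\mu U^\nu+\Theta^{\mu\nu}[F].
\]

\begin{thm}\label{main}
Let $\lambda>0$. Suppose that:
\begin{itemize}
\item $(\rho,u,E,B)$ solves \eqref{EM}-\eqref{EMin} on $[0,t_*]$, with
\begin{equation}\label{reg}
(\gamma u,E,B)\in C([0,t_*];H^3(\R^3))\cap C^1([0,t_*];H^2(\R^3)).
\end{equation}
\item $(A_\eps,\Phi_\eps)$ are smooth solutions of \eqref{YMH} on $\R^{1+3}$ with $\sup_\eps\int T_\eps^{00}(0,x)\dd x<\infty$.
\item The following convergence holds at $t=0$, as $\eps\to0$:
\begin{equation}\label{conv}
F_\eps(t)\to F(t)\quad\text{and}\quad T_\eps^{0\nu}(t)\to T^{0\nu}(t)\quad\text{in }\mathcal D'(\R^3),\qquad 0\leq\nu\leq3 .
\end{equation}
\end{itemize}
Then \eqref{conv} holds uniformly in $t\in[0,t_*]$. In particular $J_\eps^0(t)\to\rho(t)$. Moreover, on $(0,t_*)\times\R^3$,
\[
J_\eps\rightharpoonup J,\quad K_\eps\rightharpoonup0,\quad T_\eps\rightharpoonup T\quad\text{as Radon measures},\qquad F_\eps\to F\quad\text{strongly in }L^1_{\mathrm{loc}} .
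\]
\end{thm}

The hypotheses can be met for all regular data of \eqref{EM}. Cauchy data for \eqref{YMH} consist of a static pair together with $\sB$ and $\Pi=D_0\Phi$, subject to the Gauss constraint
\begin{equation}\tag{YMH$\ini$}\label{Gauss}
\eps D_j\sB_j+[\Phi,\Pi]=0 .
\end{equation}

\begin{thm}\label{data}
Let $\lambda>0$ and let $(\gamma\ini u\ini,E\ini,B\ini)\in H^3(\R^3)$ satisfy \eqref{EMin}. There are smooth Cauchy data with bounded energies that satisfy \eqref{Gauss} and for which \eqref{conv} holds at $t=0$. Their topological charges $N_\eps$ satisfy $4\pi\eps N_\eps\to1$.
\end{thm}

\begin{rem}
The particles in Theorem \ref{data} are almost minimizers of \eqref{mass}. Since like monopoles repel for $\lambda>0$, one expects the infimum to be attained by the 't~Hooft-Polyakov monopole. We neither prove nor use this. Our argument gives no rate of convergence. It also does not cover $\lambda=0$, where the Higgs field has long range and a different limit is expected.
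\end{rem}

Local solutions of \eqref{EM} are constructed in \S\ref{ss:lwp}. For \eqref{YMH} we use the global existence theorem of Eardley-Moncrief, in the form without conditions at spatial infinity due to Goganov-Kapitanskii.

\begin{thm}[\cite{EMo,GK}]\label{global}
Smooth Cauchy data on $\R^3$ satisfying \eqref{Gauss} give rise to a unique smooth solution of \eqref{YMH} on $\R^{1+3}$ with $A_0=0$.
\end{thm}

If the energy of such a solution is finite, it is conserved. This follows by integrating $\partial_\mu T^{\mu0}_\eps=0$ over truncated light cones and using \eqref{DEC}.

\subsection{Strategy and key ideas.}
Along a subsequence, $F_\eps,J_\eps,K_\eps$ have weak limits $\bar F,\bar J,\bar K$, and $T_\eps\rightharpoonup\Theta[\bar F]+\fm$ for a tensor-valued measure $\fm$. The whole mass of the monopoles is contained in $\fm$. We identify these limits by weak-strong stability, in the tradition of \cite{Brenier,BDS}.

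The first obstacle is that $\bar J$ is only a measure and $\bar F$ is only in $L^2$, so the Lorentz force has no meaning in the limit. Here we use the idea of Ben-Porat's work \cite{BP} on the semiclassical limit of the Maxwell-Schr\"odinger equation. For $(e,b)=\bar F-F$, the relative field energy is replaced by
\begin{equation}\label{corrected}
\tfrac12|e|^2+\tfrac12|b|^2-u\cdot(e\times b).
\end{equation}
This form is coercive when $|u|<1$, and the correction cancels every product of the rough current with the rough field. Related uses of the Poynting vector appear in \cite{Salvi,ASR}.

The second obstacle is specific to solitons. In the local rest frame of the fluid, the time derivative of the modulated energy contains the stress $\fm^{ij}$ and the current $\bar K^j$. Gr\"onwall's lemma requires that both be bounded \emph{linearly} by the excess energy $\fm^{00}-M\bar J^0$. At a fixed time this is false: straining each monopole by an amount $\tau$ creates a stress of order $\tau$ at an energy cost of order $\tau^2$.

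The linear bound can therefore hold only after averaging in time. For one isolated body it comes from the virial identity behind von Laue's theorem \cite{Laue}. Our monopoles, however, may cluster, collide and radiate, and we have no control on their trajectories. We build the virial multiplier directly from the solution, by projecting the energy density on a line and taking a convex envelope. This divides space into moving slabs, each of which behaves like an isolated body. The construction works whenever the energy in a ball is small compared with its radius. A blow-up argument shows that this is the case at almost every point that carries charge.

\medskip

Section \ref{s:EM} treats the limit system. Section \ref{s:local} proves the local estimates for \eqref{YMH}. Theorem \ref{main} is proved in \S\ref{s:proof} and Theorem \ref{data} in \S\ref{s:data}. We write $B(x,r)$ for balls in $\R^3$ and $\mathbb B_r(z)$ for Euclidean balls in $\R^{1+3}$, with $\mathbb B_r=\mathbb B_r(0)$. A \emph{frame} is a coordinate system obtained by a proper orthochronous Lorentz transformation. Constants may depend on $\lambda$.

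\section{Local well-posedness and weak-strong stability for \eqref{EM}}\label{s:EM}

Both results of this section rest on one identity. Let $F=(E,B)$ be a $C^1$ field with sources $(J,K)$. Poynting's theorem reads
\[
\partial_\mu\Theta^{\mu0}[F]=-\vec J\cdot E-\vec K\cdot B,\qquad
(\partial_\mu\Theta^{\mu j}[F])_j=-J^0E-\vec J\times B-K^0B+\vec K\times E .
\]
Contracting with the covector $(X_\nu)\coloneqq\gamma(1,-u)$, we get
\begin{equation}\label{Poynting}
\begin{gathered}
X_\nu\partial_\mu\Theta^{\mu\nu}[F]=-\mathcal L_u(J,K;F),\\
\mathcal L_u(J,K;F)\coloneqq\gamma(\vec J-J^0u)\cdot(E+u\times B)+\gamma(\vec K-K^0u)\cdot(B-u\times E).
\end{gathered}
\end{equation}
The expression $\mathcal L_u$ is Lorentz invariant. The quantity $X_\nu\Theta^{0\nu}[(e,b)]$ is $\gamma$ times \eqref{corrected}.

\subsection{Classical solutions of \eqref{EM}}\label{ss:lwp}
The next proof is the symmetrization of \cite[\S2.1]{BP}. No smallness is needed here, since $|u|<1$ holds automatically.

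\begin{thm}\label{lwp}
If $(\gamma\ini u\ini,E\ini,B\ini)\in H^3(\R^3)$ satisfies \eqref{EMin}, then \eqref{EM} has a solution in the class \eqref{reg} for some $t_*>0$.
\end{thm}

\begin{proof}
Take $(\gamma u,E,B)\in\R^9$ as the unknown, and couple the momentum equation to
\[
\mathcal M_uF\coloneqq\big(\partial_tE-\curl B+u\Div E,\ \partial_tB+\curl E+u\Div B\big)=0 .
\]
Let $\mathbf A^\mu(u)$ be the Hessian of the quadratic form $F\mapsto X_\nu\Theta^{\mu\nu}[F]$. These matrices are symmetric and $\mathbf A^0$ is positive definite. Identity \eqref{Poynting} says that $F\cdot\mathbf A^\mu\partial_\mu F=F\cdot\mathbf A^0\mathcal M_uF$. The values of $F$ and of its derivatives at a point are arbitrary, so $\mathbf A^0\mathcal M_u=\mathbf A^\mu\partial_\mu$.

The system is thus symmetric hyperbolic with smooth coefficients, and its source term vanishes at the origin. Such systems have local solutions in $C_tH^3\cap C^1_tH^2$ \cite{Kato}. Finally, $\Div B$ and $\rho\coloneqq\Div E$ both solve the continuity equation with velocity $u$. Hence $\Div B=0$ and $\rho\geq0$.
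\end{proof}

\subsection{Weak-strong stability}
We now define the class to which all limits of \eqref{YMH} will be shown to belong.

\begin{defn}\label{relaxed}
A \emph{relaxed solution} consists of a field $\bar F\in L^\infty(\R;L^2(\R^3))$ and a symmetric tensor $\fm$ with the following properties.
\begin{itemize}
\item[i.] The components of $\fm$ and of the sources $\bar J,\bar K$ of $\bar F$ are finite measures on $\R^3$, bounded and weakly measurable in $t$.
\item[ii.] The tensor $\bar T\coloneqq\Theta[\bar F]+\fm$ satisfies $\partial_\mu\bar T^{\mu\nu}=0$.
\item[iii.] In every frame, the following inequalities between measures on $\R^{1+3}$ hold:
\begin{equation}\label{closure}
\big|(\fm^{0j}-M\bar J^j)_j\big|\leq\fm^{00}-M\bar J^0,\qquad |\fm^{11}|+|\bar K^1|\leq16\,(\fm^{00}-M\bar J^0).
\end{equation}
\end{itemize}
\end{defn}

By \eqref{sources} and ii., the quantities $\bar F$, $\bar T^{0\nu}$ and $\bar J^0=\Div\bar E$ have representatives that are weakly continuous in $t$. We always use these. Given also a solution of \eqref{EM}, we put
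\begin{equation}\label{SP}
S\coloneqq\bar T-2\Theta[F,\bar F]+\Theta[F]=\fm+\Theta[\bar F-F],\qquad \mathcal P^\mu\coloneqq X_\nu S^{\mu\nu}-M\bar J^\mu .
\end{equation}
With the weight $\omega(x)=\exp(-\sqrt{1+|x|^2})$, the \emph{corrected modulated energy} is
\[
\mathcal G(t)\coloneqq\int_{\R^3}\omega\dd\mathcal P^0(t).
\]
It is a continuous function of $t$, by the first expression for $S$.

\begin{thm}\label{ws}
Let $(\bar F,\fm)$ be a relaxed solution and let $(\rho,u,E,B)$ solve \eqref{EM} in the class \eqref{reg}. Then
\[
0\leq\mathcal G(t)\leq e^{Ct}\mathcal G(0)\qquad\text{for }t\in[0,t_*],
\]
where $C$ depends only on $(u,E,B)$. If $\mathcal G(0)=0$, then $\bar F=F$, $\bar J=J$, $\bar K=0$ and $\bar T=T$ on $(0,t_*)\times\R^3$.
\end{thm}

\begin{proof}
\textbf{Step 1. The divergence of $\mathcal P$.} We claim that, in $\mathcal D'((0,t_*)\times\R^3)$,
\begin{equation}\label{divP}
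\partial_\mu\mathcal P^\mu=S^{\mu\nu}\partial_\mu X_\nu+\mathcal L_u(\bar J,\bar K;F).
\end{equation}
Suppose first that $\bar F$ and $\bar T$ are smooth. Polarizing \eqref{Poynting} gives
\[
X_\nu\partial_\mu S^{\mu\nu}=\mathcal L_u(\bar J,\bar K;F)+\mathcal L_u(J,0;\bar F-F).
\]
The last term vanishes because $\vec J=J^0u$. Since $\partial_\mu\bar J^\mu=0$, we obtain \eqref{divP}. Both sides of \eqref{divP} are affine in $(\bar F,\bar J,\bar K,\bar T)$, and $X,F$ are $C^1$. The general case therefore follows by mollifying $\bar F$ and $\bar T$.

\textbf{Step 2. The estimate in the rest frame.} Write all measures as densities with respect to one positive measure on $\R^{1+3}$. By using a countable dense set of frames, we see that at almost every point \eqref{closure} holds in all frames simultaneously. Every Maxwell tensor satisfies $|(\Theta^{0j})_j|\leq\Theta^{00}$ and $|\Theta^{11}|\leq\Theta^{00}$. Hence \eqref{closure} also holds with $S$ in place of $\fm$.

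Fix such a point, and a frame in which $U=(1,0)$ at that point. There $\mathcal P^\mu=S^{\mu0}-M\bar J^\mu$. Using all rotations of this frame, we get
\begin{equation}\label{rest}
|(\mathcal P^j)_j|\leq\mathcal P^0,\qquad |S^{ij}|+|\bar K^j|\leq C\mathcal P^0 .
\end{equation}
At the same point $\partial_\mu X_0=0$ and $\partial_\mu X_j=-\partial_\mu U^j$. The momentum equation, which is Lorentz covariant, reads $M\partial_0U^j=E_j$. So the density of the right-hand side of \eqref{divP} is
\[
-\mathcal P^j\partial_0U^j-S^{ij}\partial_iU^j+\bar K^jB_j ,
\]
and by \eqref{rest} this is at most $C\mathcal P^0$ in absolute value. The first inequality in \eqref{rest} says that $\mathcal P$ is future causal, which does not depend on the frame. As $\gamma$ is bounded, we conclude that in the original frame
\[
|(\mathcal P^j)_j|\leq\mathcal P^0,\qquad |\partial_\mu\mathcal P^\mu|\leq C\mathcal P^0 .
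\]
Since $|\nabla\omega|\leq\omega$, it follows that $\mathcal G\geq0$ and $\mathcal G'\leq C\mathcal G$ in $\mathcal D'(0,t_*)$. This proves the estimate.

\textbf{Step 3. Uniqueness.} If $\mathcal G(0)=0$, then $\mathcal P=0$. In the rest frame, $\mathcal P^0$ is the sum of the nonnegative terms $\fm^{00}-M\bar J^0$ and $\Theta^{00}[\bar F-F]$. Hence $\bar F=F$, and taking sources gives $\bar J=J$ and $\bar K=0$. By \eqref{rest}, in the rest frame $\fm^{ij}=0$ and $\fm^{0\nu}=MJ^\nu$. That is, $\fm=M\rho\gamma^{-1}U\otimes U$.
\end{proof}

\section{Local estimates for \eqref{YMH}}\label{s:local}

This section proves an averaged form of \eqref{closure} for solutions of small energy. We drop the subscript $\eps$ from $T_\eps,J_\eps,K_\eps$.

\subsection{A lower bound on the static energy}
A static pair on $\R^3$ with $\eps=1$ is of \emph{Dirac type} if, for some $q\neq0$ and all large $|x|$,
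\begin{equation}\label{Dirac}
|\Phi|=1,\qquad D\Phi=0,\qquad \sE=\frac q{4\pi}\frac x{|x|^3}\,\Phi .
\end{equation}
Its charge $\int J^0$ equals $q$. An example is $\Phi=\chi\hat x$, $A_j=-\chi[\hat x,\partial_j\hat x]$, where $\hat x=x/|x|$ and $\chi$ is smooth, zero near the origin and one near infinity.

\begin{lem}\label{static}
For every $\eta\in(0,1)$ there exist $\Lambda\geq1$ and $\delta>0$ with the following property. Let $\eps\leq\delta$, and let $(A,\Phi)$ be a static pair on $\overline{B(0,2)}$ with $\int_{B(0,2)}\wst\leq\cE\leq\delta$. Then there are finitely many disjoint closed balls $\cB_j\subset B(0,2)$, with radii satisfying $\sum_jr_j\leq\Lambda\cE$, such that
\begin{equation}\label{lower}
M\Big|\int\zeta J^0\dd x\Big|\leq\sum_j\int_{\cB_j}\zeta\wst\dd x+\eta\|\zeta\|_{C^1}\cE
\qquad\text{for all }0\leq\zeta\in C^1_c(B(0,1)).
\end{equation}
In addition, the infimum \eqref{mass} is unchanged if it is restricted to pairs of Dirac type.
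\end{lem}

The proof uses two tools from Ginzburg-Landau theory: a preliminary regularization in the spirit of \cite{AB}, and the ball growth method of Jerrard \cite{Jerrard-balls} and Sandier \cite{Sandier}. The abelian field in Step 3 is that of 't~Hooft \cite{tHooft}.

\begin{proof}
Let $M_0\in[M,\infty)$ be the infimum over pairs of Dirac type. We prove \eqref{lower} with $M_0$ in place of $M$, and show at the end that $M_0=M$.

Dilate space by $L=1/\eps$. This multiplies lengths, energies and charges by $L$. We may therefore assume that $\eps=1$, that the domain is $B(0,2L)$, and that
\[
L\geq1/\delta,\qquad \cE\leq\delta L,\qquad \operatorname{supp}\zeta\subset B(0,L),\qquad 0\leq\zeta\leq1,\qquad |\nabla\zeta|\leq1/L .
\]

\textbf{Step 1. Regularization of the Higgs field.} Let $\Phi_1=2\Phi/(1+|\Phi|^2)$. Then $|\Phi_1|\leq1$, $|D\Phi_1|\leq2|D\Phi|$ and $|\Phi_1-\Phi|^2\leq CV(\Phi)$. Let $\Psi$ be the smooth solution of
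\[
\Psi-D_jD_j\Psi=\Phi_1\ \text{ in }B(0,2L),\qquad \Psi=\Phi_1\ \text{ on }\partial B(0,2L).
\]
It minimizes $\int|D\Psi|^2+|\Psi-\Phi_1|^2$, so this integral is at most $\int|D\Phi_1|^2\leq8\cE$. Since $\frac12\Delta|\Psi|^2\geq|\Psi|(|\Psi|-1)$, the maximum principle gives $|\Psi|\leq1$.

Take $\chi\in C_c^\infty(B(0,2L);[0,1])$ with $\chi=1$ on $B(0,2L-1)$ and $|\nabla\chi|\leq2$. Put
\[
I_1=\int\chi^4|D\Psi|^4,\qquad I_2=\int\chi^4|D^2\Psi|^2 .
\]
Integration by parts gives
\[
I_1=-\int\big\langle\Psi,D_j(\chi^4|D\Psi|^2D_j\Psi)\big\rangle\leq CI_1^{1/2}\big(I_2^{1/2}+\cE^{1/2}\big).
\]
For $\beta_j=\chi^2D_j\Psi$, it also gives
\[
\int|D\beta|^2\leq\int\Big(\tfrac12\sum_{i,j}|D_i\beta_j-D_j\beta_i|^2+|D_j\beta_j|^2+C|\sE||\beta|^2\Big).
\]
Since $(D_iD_j-D_jD_i)\Psi=[\mathcal F_{ij},\Psi]$ and $D_jD_j\Psi=\Psi-\Phi_1$, we find $I_2\leq C(\cE+\cE^{1/2}I_1^{1/2})$. The two inequalities yield $I_1\leq C\cE$. Thus
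\begin{equation}\label{wtilde}
\tilde w\coloneqq\wst+|\Psi-\Phi|^2+|D\Psi|^2+|D\Psi|^4\qquad\text{satisfies}\qquad\int_{B(0,2L-1)}\tilde w\leq C\cE .
\end{equation}
Note that $(1-|\Psi|)^2\leq C\tilde w$.

\textbf{Step 2. Choice of the balls.} Let $\Sigma=\{|x|\leq\frac32L:\ |\Psi(x)|\leq\frac12\}$. We have $|\nabla|\Psi||\leq|D\Psi|$, and $W^{1,4}$ embeds in $C^0$. Hence $\int_{B(x,1)}\tilde w\geq c$ for each $x\in\Sigma$. A maximal $2$-separated subset of $\Sigma$ therefore has at most $C\cE$ points. The closed balls of radius $4$ around these points cover the $2$-neighborhood of $\Sigma$.

Whenever two balls meet, replace them by one ball that contains both and whose radius is the sum of the two radii. Once the balls are disjoint, let the radii grow according to $\dot r_j=r_j$, merging again at each contact, for a time $\tau\geq1$. The sum of the radii remains at most $\Lambda\cE$, with $\Lambda=Ce^{\tau}$. We take $\delta$ so small that $\Lambda\delta\leq1/10$. Then all the balls lie in $\overline{B(0,1.7L)}$.

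Put $\hat w(x)=\tilde w(x)+\int_{B(x,2)}\tilde w$. The growing spheres sweep each point at most once. So, by \eqref{wtilde}, there is a time at which the balls $\cB_j=\overline{B(x_j,r_j)}$ are disjoint and
\begin{equation}\label{spheres}
\sum_jr_j\int_{\partial\cB_j}\hat w\leq C\cE/\tau .
\end{equation}
We keep those balls that meet $\overline{B(0,L)}$. Then $|\Psi|>\frac12$ on $B(0,L)\setminus\bigcup_j\cB_j$ and on each shell $\Omega_j=\{r_j-1\leq|x-x_j|\leq r_j\}$. By Fubini's theorem, $\int_{\Omega_j}\tilde w\leq C\int_{\partial\cB_j}\hat w$.

\textbf{Step 3. The energy in one ball.} Where $|\Psi|>\frac12$, set
\[
n=\Psi/|\Psi|,\qquad W=[n,Dn],\qquad A^\circ=A-W .
\]
The section $n$ is parallel for $A^\circ$. So the curvature $\mathcal F^\circ$ of $A^\circ$, written as a vector field, is $h\,n$ for a real field $h$ with $\Div h=0$. For a real function $\chi$, the curvature of $A^\circ+\chi W$ is
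\begin{equation}\label{interp}
\mathcal F^\circ+\chi\,d_{A^\circ}W+d\chi\wedge W+\tfrac12\chi^2[W\wedge W].
\end{equation}
Take $\chi=1$ and use $\langle n,d_{A^\circ}W\rangle=0$. This gives $|h-\langle n,\sE\rangle|\leq C|D\Psi|^2$ and $|d_{A^\circ}W|^2\leq C\tilde w$. Since $|\Phi-n|^2\leq C\tilde w$, we get
\begin{equation}\label{hbounds}
|h|^2\leq C\tilde w,\qquad |h-\langle\Phi,\sE\rangle|\leq C\tilde w .
\end{equation}
Let $q_j=\int_{\partial\cB_j}h\cdot\nu$, with $\nu$ the outer normal. We claim that
\begin{equation}\label{oneball}
M_0|q_j|\leq\int_{\cB_j}\wst+Cr_j\int_{\partial\cB_j}\hat w .
\end{equation}
We may assume $q_j\neq0$ and $x_j=0$. We build a pair of Dirac type with charge $q_j$ in three moves.

First, let $\chi$ be a cutoff equal to $1$ for $|x|\leq r_j-1$ and to $0$ for $|x|\geq r_j-\frac12$. On $\Omega_j$, replace $(A,\Phi)$ by $(A^\circ+\chi W,\ \chi\Phi+(1-\chi)n)$. The new energy density on $\Omega_j$ is at most $C\tilde w$. This follows from \eqref{interp} and from the bounds
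\[
|W|^2|\Phi|^2\leq C\big(|W|^2+|W|^4+V(\Phi)\big),\qquad |\Phi-n|^4\leq C\big(|\Phi-n|^2+V(\Phi)\big).
\]

Second, extend the pair to $\R^3$ by pulling it back under the radial retraction onto $\cB_j$. Outside $\cB_j$ the Higgs field is a parallel unit section, and the curvature is radial, of size $(r_j/|x|)^2|h\cdot\nu|$. The added energy is $\frac12r_j\int_{\partial\cB_j}|h\cdot\nu|^2$. Smoothing the retraction near $|x|=r_j$ changes the energy by an arbitrarily small amount.

Third, far away the curvature is now the pullback of a $2$-form on the sphere with integral $q_j$. It differs from the uniform one by $d\alpha$, where $\alpha$ is the pullback of a $1$-form on the sphere. Subtract $\chi_R\,\alpha\,n$ from the connection, where $\chi_R$ rises from $0$ to $1$ between $|x|=R$ and $|x|=2R$. This produces \eqref{Dirac}, and the change of energy tends to $0$ as $R\to\infty$. The definition of $M_0$ now gives \eqref{oneball}.

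\textbf{Step 4. Conclusion.} We have $\int\zeta J^0=-\int\nabla\zeta\cdot\langle\Phi,\sE\rangle$. Outside the balls, replace $\langle\Phi,\sE\rangle$ by $h$ and integrate by parts. By \eqref{hbounds},
\[
\Big|\int\zeta J^0-\sum_jq_j\zeta(x_j)\Big|\leq\frac{C\cE}L+\frac1L\sum_j\Big(r_j\int_{\partial\cB_j}|h|+\int_{\cB_j}|\Phi||\sE|\Big).
\]
We use $|h|\leq r_j^{-1}+Cr_j\tilde w$ and $|\Phi||\sE|\leq r_j^{-1}+Cr_j\wst$. Since $r_j/L\leq\Lambda\delta$ and $\sum_jr_j\leq\Lambda\cE$, the right-hand side is at most $C\Lambda^2\delta\,\cE$. Also $|\zeta-\zeta(x_j)|\leq\Lambda\delta$ on $\cB_j$. With \eqref{spheres} and \eqref{oneball}, we arrive at
\[
M_0\Big|\int\zeta J^0\Big|\leq\sum_j\int_{\cB_j}\zeta\wst+C\big(\tau^{-1}+\Lambda^2\delta\big)\cE .
\]
Choosing $\tau$ large and then $\delta$ small proves \eqref{lower} with $M_0$.

Finally, apply this inequality to any static pair of finite energy on $\R^3$. Take $\zeta=\zeta_0(\cdot/L)$, where $0\leq\zeta_0\leq1$ and $\zeta_0=1$ near $0$. Letting $L\to\infty$ and then $\eta\to0$ gives $M_0|\int J^0|\leq\int\wst$. Hence $M_0=M$.
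\end{proof}

\subsection{A virial multiplier}
The next lemma concerns one space dimension. Convex envelopes of this kind are familiar from sticky particle dynamics \cite{BG}. Here the envelope groups the energy into intervals, and the multiplier moves with the mean velocity of each interval.

\begin{lem}\label{multiplier}
Let $\mathsf e,\mathsf p\in C_c^\infty((-1,1)^2)$ be functions of $(t,s)$ with $|\mathsf p|\leq\mathsf e$. Suppose that, for some $\theta\leq1$ and all $t$,
\[
\int\mathsf e\dd s\leq\theta,\qquad \int|\partial_t\mathsf e+\partial_s\mathsf p|\dd s\leq\theta .
\]
Then there are a Lipschitz function $Y:\R^2\to[0,\theta]$ and an open set $Z\subset\R^2$ such that:
\begin{itemize}
\item[i.] $0\leq\partial_sY\leq1$ and $|\partial_tY|\leq\partial_sY+\theta$ almost everywhere, and $\partial_sY=1$ on $Z$.
\item[ii.] For almost every $t$ and each component $I$ of $\{s:(t,s)\in Z\}$, the function $\partial_tY(t,\cdot)$ is almost everywhere constant on $I$, and
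\[
\Big|\partial_tY+\frac{\int_I\mathsf p\dd s}{\int_I\mathsf e\dd s}\Big|\leq\theta .
\]
\item[iii.] If $(t,a)\notin Z$, then $\int_{a-r}^{a+r}\mathsf e(t,s)\dd s\leq4r$ for all $r>0$.
\end{itemize}
\end{lem}

\begin{proof}
\textbf{Step 1. Construction.} Let
\[
G(t,s)=\frac{s^2}2-\int_{-\infty}^s(s-s')\,\mathsf e(t,s')\dd s' .
\]
Then
\begin{equation}\label{Gder}
s-\theta\leq G_s\leq s,\qquad G_{ss}=1-\mathsf e,\qquad |G_{ts}-\mathsf p|\leq\theta .
\end{equation}
Let $H(t,\cdot)$ be the convex envelope of $G(t,\cdot)$, and let $Z=\{H<G\}$. At fixed $t$, the components $(a,b)$ of this set are bounded. On each of them $H$ is affine and tangent to $G$ at both ends. At every other point the tangent line to $G$ lies below $G$. In particular $H$ is differentiable in $s$, and we set $Y=s-H_s$.

For $s\leq-2$ the tangent to $G$ at $s$ lies below $G$, because $\frac12(s'-s)^2\geq\theta(s'+1)_+$ for all $s'$. Hence
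\begin{equation}\label{HY}
H(t,s)=\frac{s^2}2-\int_{-2}^sY(t,s')\dd s' .
\end{equation}

\textbf{Step 2. Proof of i.} Comparing chords of $G$ with the line that supports $H$ at $s$ gives
\[
H_s(t,s)=\sup_{a<s}\ \inf_{b>s}\ \frac1{b-a}\int_a^bG_s(t,s')\dd s' .
\]
So the map $G_s\mapsto H_s$ preserves order, and it commutes with translations and with adding constants. The first relation in \eqref{Gder} then gives $0\leq Y\leq\theta$. The other two give, for $r>0$,
\[
G_s(t,s+r)\leq G_s(t,s)+r,\qquad G_s(t\pm r,s+r)\leq G_s(t,s)+(1+\theta)r .
\]
Both inequalities pass to $H_s$. Since $H_s$ is nondecreasing in $s$, it is Lipschitz in $(t,s)$, with $0\leq H_{ss}\leq1$ and $|H_{st}|+H_{ss}\leq1+\theta$. This is i. By \eqref{HY}, $H$ is continuous, so $Z$ is open.

\textbf{Step 3. Proof of ii. and iii.} Fix $t$ such that $\partial_tY(t,s)$ exists for almost every $s$. By \eqref{HY} and dominated convergence, $H_t(t,s)$ exists for every $s$ and equals $-\int_{-2}^s\partial_tY$.

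Let $I=(a,b)$ be a component at time $t$. The function $G-H\geq0$ vanishes at $(t,a)$ and $(t,b)$, so $H_t=G_t$ at these two points. For $\vartheta\in[0,1]$, the function
\[
\vartheta H(\cdot,a)+(1-\vartheta)H(\cdot,b)-H(\cdot,\vartheta a+(1-\vartheta)b)
\]
is nonnegative and vanishes at time $t$, so its derivative vanishes there. Thus $H_t(t,\cdot)$ is affine on $[a,b]$, and $\partial_tY=-|I|^{-1}\int_IG_{ts}$ almost everywhere on $I$. Moreover $G_s(t,a)=G_s(t,b)$, which means that $|I|=\int_I\mathsf e$. With \eqref{Gder}, this proves ii.

If $(t,a)\notin Z$, then $G(t,a+2r)+G(t,a-2r)\geq2G(t,a)$. This reads $\int(2r-|s-a|)_+\,\mathsf e\dd s\leq4r^2$, which implies iii.
\end{proof}

\subsection{The closure relations at small energy}
Fix from now on a function $\zeta\in C_c^\infty(\mathbb B_1)$ with $\zeta\geq0$, $\int\zeta=1$ and $\zeta>0$ on $\overline{\mathbb B_{1/2}}$. Write $\av f=\int\zeta f\dd t\dd x$. For a solution of \eqref{YMH}, define
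\[
F_\zeta\coloneqq\av{F_\eps},\qquad \fm_\zeta\coloneqq\av T-\Theta[F_\zeta],\qquad \mathcal X\coloneqq\fm_\zeta^{00}-M\av{J^0} .
\]

\begin{prop}\label{dilute}
For every $\eta\in(0,1)$ there is $\delta>0$ with the following property. If $\eps\leq\delta$ and $(A,\Phi)$ is a smooth solution of \eqref{YMH} with $\cE\coloneqq\int_{\mathbb B_{16}}T^{00}\leq\delta$, then
\begin{gather}
\big|(\fm_\zeta^{0j}-M\av{J^j})_j\big|\leq\mathcal X+\eta\cE,\label{d1}\\
|\fm_\zeta^{11}|+|\av{K^1}|+\av{\,|F_\eps-F_\zeta|\,}^2\leq16\,\mathcal X+\eta\cE .\label{d2}
\end{gather}
\end{prop}

\begin{proof}
It suffices to obtain errors $C\eta\cE$ with $C$ independent of $\eta$. Let $\Lambda$ be given by Lemma \ref{static}. We decrease $\delta$ several times, depending only on $\eta$.

\textbf{Step 1. Subtracting the mean field.} Define $\tilde T$ and $\tilde K$ by \eqref{Teps} and \eqref{JK}, with $\sF$ replaced by $\sF-F_\zeta\Phi$. Since \eqref{DEC} is algebraic, each of $|(\tilde T^{0j})_j|$, $|\tilde T^{11}|$ and $|\tilde K^1|$ is at most $\tilde T^{00}$. The energy bound gives
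\[
\big\||\Phi|^2-1\big\|_{L^2(\mathbb B_1)}\leq C\eps\cE^{1/2},\qquad |F_\zeta|\leq C\cE^{1/2}.
\]
We have $\tilde T=T-2\Theta[F_\zeta,F_\eps]+|\Phi|^2\Theta[F_\zeta]$. The difference $K-\tilde K$ is bilinear in $F_\zeta$ and $\nabla_{t,x}(|\Phi|^2-1)$. Integrating the latter by parts, we get
\begin{equation}\label{tildeav}
\av{\tilde T}=\fm_\zeta+O(\eps\cE),\qquad \av{\tilde K}=\av K+O(\eps\cE).
\end{equation}
Pointwise, Young's inequality gives
\begin{equation}\label{tildept}
|\tilde T-T|+|\tilde K-K|\leq\mathsf r+C\eta^{-1}\cE,\qquad \mathsf r\coloneqq\eta T^{00}+C\eta^{-1}\cE\,\big||\Phi|^2-1\big| .
\end{equation}
For small $\delta$ we have $\av{\mathsf r}\leq C\eta\cE$. So on any set of measure at most $\eta^2$ we may exchange $(T,K)$ and $(\tilde T,\tilde K)$, at a cost $C\eta\cE$.

\textbf{Step 2. Proof of \eqref{d1}.} Let $y\in\R^3$ with $|y|\leq1$, and let $|s|\leq2$. Pull the solution back by the map $x\mapsto(s+y\cdot x,x)$. The resulting static pair has field $\sE+y\times\sB$ and covariant gradient $D\Phi+yD_0\Phi$. Its charge density is $J^0-y_jJ^j$, and its energy density $\wst_y$ satisfies
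\[
T^{00}-y_jT^{0j}=\wst_y+\tfrac12\big(|\sB|^2-|y\times\sB|^2\big)+\tfrac12(1-|y|^2)|D_0\Phi|^2\geq\wst_y .
\]
Integrate $\partial_\mu T^{\mu0}=0$ over the region $\{t_0\leq t\leq s+y\cdot x,\ |x|\leq6-t\}$, and average over $t_0\in[-5,-4]$. The flux through the lateral boundary is nonnegative, so
\begin{equation}\label{slices}
\int_{B(0,2)}(T^{00}-y_jT^{0j})(s+y\cdot x,x)\dd x\leq\cE .
\end{equation}
Thus Lemma \ref{static} applies on each slice. Its balls have total volume at most $C(\Lambda\cE)^3\leq\eta^2$. Inside the balls we use \eqref{tildept}, and outside them we use $\tilde T^{00}-y_j\tilde T^{0j}\geq0$. On each slice this gives
\[
M\int\zeta\,(J^0-y_jJ^j)\dd x\leq\int\zeta\,(\tilde T^{00}-y_j\tilde T^{0j}+C\mathsf r)\dd x+C\eta\cE .
\]
Integrate in $s$, use \eqref{tildeav}, and optimize over $y$. This proves \eqref{d1}.

\textbf{Step 3. The slabs.} Let $\kappa=\Lambda/\eta$. We apply Lemma \ref{multiplier}, with $s=x_1$, to
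\[
\mathsf e=\kappa\int\zeta T^{00}\dd x_2\dd x_3,\qquad \mathsf p=\kappa\int\zeta T^{01}\dd x_2\dd x_3 .
\]
By $\partial_\mu T^{\mu0}=0$ and \eqref{slices} with $y=0$, its hypotheses hold with $\theta=C\kappa\cE$. We regard $Y$ and $Z$ as independent of $(x_2,x_3)$, and put $Z'=Z\cup\{\partial_1Y\geq\eta\}$. Since $\int\partial_1Y\dd x_1\leq\theta$, we have $|Z'\cap\mathbb B_1|\leq C\theta/\eta$. We take $\delta$ so small that this measure is at most $\eta^2$ and $\theta\leq\eta$.

At each time $t\in(-1,1)$, consider the balls given by Lemma \ref{static}. If $\cB_j$ is not contained in the time-$t$ section of $Z$, then $\int_{\cB_j}\zeta T^{00}\dd x\leq8r_j/\kappa$ by Lemma \ref{multiplier} iii. Together, such balls contribute at most $8\eta\cE$ to \eqref{lower}. Integrating in $t$, we get
\[
M\av{J^0}\leq\av{\one_Z\wst}+C\eta\cE .
\]
On the other hand, Step 1 gives
\[
\fm_\zeta^{00}\geq\av{\one_{Z'}T^{00}}+\av{(1-\one_{Z'})\tilde T^{00}}-C\eta\cE .
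\]
Subtracting these inequalities, we obtain
\begin{equation}\label{excess}
\mathcal D\coloneqq\av{\one_Z\wkin}+\av{\one_{Z'\setminus Z}T^{00}}+\av{(1-\one_{Z'})\tilde T^{00}}\leq\mathcal X+C\eta\cE .
\end{equation}

\textbf{Step 4. The virial identity.} Let $Q^\mu$ be either $T^{\mu1}$ or $K^\mu$, and let $\tilde Q^\mu$ be its counterpart from Step 1. Testing $\partial_\mu Q^\mu=0$ against $\zeta Y$ gives
\begin{equation}\label{virial}
\big|\av{Q^0\partial_tY+Q^1\partial_1Y}\big|\leq C\theta\cE .
\end{equation}
By Lemma \ref{multiplier} i., the integrand is bounded by $3T^{00}$ on $Z'\setminus Z$, and by $3\eta T^{00}$ outside $Z'$. On $Z$ we have $\partial_1Y=1$.

Consider one slab $I\times\R^2$ of $Z$ at a fixed time. Let $\cE_I^{\mathrm{st}}$ and $\cE_I^{\mathrm{kin}}$ be the integrals of $\zeta\wst$ and $\zeta\wkin$ over it. By \eqref{DEC}, the integrals of $\zeta T^{01}$ and $\zeta Q^0$ over the slab are both bounded by $2(\cE_I^{\mathrm{st}}\cE_I^{\mathrm{kin}})^{1/2}$. Lemma \ref{multiplier} ii. then gives
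\[
\Big|\int_{I\times\R^2}\zeta Q^0\partial_tY\dd x\Big|
\leq\frac{4\cE_I^{\mathrm{st}}\cE_I^{\mathrm{kin}}}{\cE_I^{\mathrm{st}}+\cE_I^{\mathrm{kin}}}+\theta\big(\cE_I^{\mathrm{st}}+\cE_I^{\mathrm{kin}}\big).
\]
The first term on the right is at most $4\cE_I^{\mathrm{kin}}$. We sum over the slabs, integrate in time and use \eqref{virial}:
\[
|\av{\one_ZQ^1}|\leq4\av{\one_Z\wkin}+3\av{\one_{Z'\setminus Z}T^{00}}+C\eta\cE .
\]
Consequently, by Step 1,
\begin{equation}\label{Qbound}
|\av{\tilde Q^1}|\leq|\av{\one_ZQ^1}|+\av{\one_{Z'\setminus Z}T^{00}}+\av{(1-\one_{Z'})\tilde T^{00}}+C\eta\cE\leq4\mathcal D+C\eta\cE .
\end{equation}

\textbf{Step 5. Conclusion.} We write
\[
F_\eps-F_\zeta=\langle\Phi,\sF-F_\zeta\Phi\rangle+(|\Phi|^2-1)F_\zeta .
\]
For small $\delta$ we have $\av{|\Phi|^2}\leq2$ and $\av{\one_{Z'}|\Phi|^2}\leq C\eta^2$. Apply the Cauchy-Schwarz inequality separately on $Z'$ and on its complement:
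\[
\av{\,|F_\eps-F_\zeta|\,}\leq2\mathcal D^{1/2}+C\eta\cE^{1/2}.
\]
Together with \eqref{tildeav} and \eqref{Qbound}, this bounds the left-hand side of \eqref{d2} by $16\mathcal D+C\eta\cE$. Now \eqref{excess} gives \eqref{d2}.
\end{proof}

\section{The limit of many monopoles: Proof of Theorem \ref{main}}\label{s:proof}

We first describe the limits of arbitrary solutions of bounded energy. This holds for all times and needs no preparation of the data.

\begin{thm}\label{compact}
Let $(A_\eps,\Phi_\eps)$ be smooth solutions of \eqref{YMH} on $\R^{1+3}$ with bounded energies, and let $\eps\to0$. Along a subsequence, $(F_\eps,J_\eps,K_\eps,T_\eps)$ converges in the sense of Radon measures to $(\bar F,\bar J,\bar K,\Theta[\bar F]+\fm)$, where $(\bar F,\fm)$ is a relaxed solution. Moreover, $F_\eps(t)$ and $T_\eps^{0\nu}(t)$ converge in $\mathcal D'(\R^3)$, locally uniformly in $t$.
\end{thm}

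\begin{proof}
\textbf{Step 1. Weak limits.} By \eqref{DEC}, $J_\eps$, $K_\eps$ and $T_\eps$ are bounded in $L^\infty_tL^1_x$. Also $|\Phi_\eps|^2-1=O(\eps)$ in $L^\infty_tL^2_x$, and
\begin{equation}\label{Fbound}
|F_\eps|\leq|\sF|+C\eps T_\eps^{00}.
\end{equation}
So we may extract limits $\bar F,\bar J,\bar K,\bar T$, with $\bar F\in L^\infty_tL^2_x$. We set $\fm=\bar T-\Theta[\bar F]$. The linear equations \eqref{sources} and $\partial_\mu T_\eps^{\mu\nu}=0$ pass to the limit. They also show that $F_\eps$ and $T_\eps^{0\nu}$, tested in $x$, are uniformly Lipschitz in $t$. This gives the last assertion.

It remains to prove \eqref{closure}. The argument below uses only the equation \eqref{YMH} and local bounds in space-time. Both are preserved by Lorentz transformations, so it applies in every frame.

For a continuous, compactly supported field $\psi$, replace $\sF$ by $\sF-\psi\Phi_\eps$ in \eqref{Teps}. The resulting tensor is
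\[
T_\eps-2\Theta[\psi,F_\eps]+|\Phi_\eps|^2\Theta[\psi],
\]
which converges to $\fm+\Theta[\bar F-\psi]$. We pass to the limit in its algebraic bounds and then let $\psi\to\bar F$ in $L^2_{\mathrm{loc}}$. This gives
\begin{equation}\label{mDEC}
|(\fm^{0j})_j|\leq\fm^{00},\qquad |\fm^{\mu\nu}|\leq\fm^{00}.
\end{equation}
In particular, $\fm$, $\bar J$, $\bar K$ and $|\bar F|^2\dd z$ are bounded by a multiple of $\mu\coloneqq\bar T^{00}$.

\textbf{Step 2. Choice of a point and of scales.} By the Besicovitch differentiation theorem, $\mu$-almost every $z_0\in\R^{1+3}$ has the following properties:
\begin{itemize}
\item[(a)] $z_0$ is a $\mu$-Lebesgue point of the densities of $\fm,\bar J,\bar K$ with respect to $\mu$.
\item[(b)] $\liminf_{r\to0}r^{-4}\mu(\mathbb B_r(z_0))>0$.
\item[(c)] $\int_{\mathbb B_r(z_0)}|\bar F-F_0|^2\dd z=o\big(\mu(\mathbb B_r(z_0))\big)$ for some constant field $F_0$.
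\end{itemize}
To check (c), note that it follows from (b) at the $L^2$-Lebesgue points of $\bar F$. The remaining points form a Lebesgue null set. On that set the $\mu$-density of $|\bar F|^2\dd z$ vanishes $\mu$-almost everywhere, so $F_0=0$ works.

Fix such a point $z_0$. We must check \eqref{closure} for the densities at $z_0$. If the densities of $\bar J$ and $\bar K$ both vanish there, this follows from \eqref{mDEC}. So assume that they do not.

By (b), there is a sequence $r\to0$ along which
\[
m_r\coloneqq\mu(\mathbb B_{32r}(z_0))\leq64^5\mu(\mathbb B_{r/2}(z_0)).
\]
Indeed, otherwise iteration would give $\mu(\mathbb B_r(z_0))=O(r^5)$. Let $\zeta_r(z)=\zeta((z-z_0)/r)$. Along this sequence, $\int\zeta_r\dd\mu$ is comparable to $m_r$, with absolute constants. Constant fields have no sources, so (a), \eqref{sources} and (c) give
\[
c\,m_r\leq\Big|\int\zeta_r\dd(\bar J,\bar K)\Big|\leq\frac Cr\int_{\mathbb B_r(z_0)}|\bar F-F_0|\dd z=o\big(r\,m_r^{1/2}\big)
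\]
for some $c=c(z_0)>0$. Therefore
\begin{equation}\label{lowdensity}
m_r=o(r^2).
\end{equation}

\textbf{Step 3. Blow-up.} Pull the solutions back by $z\mapsto z_0+rz$. They then solve \eqref{YMH} with parameter $\eps/r$. The field $F_\eps$ is multiplied by $r$, and $T_\eps,J_\eps,K_\eps$ are multiplied by $r^2$. The quantity $\cE$ of Proposition \ref{dilute} becomes $r^{-2}\int_{\mathbb B_{16r}(z_0)}T_\eps^{00}$, whose upper limit as $\eps\to0$ is at most $r^{-2}m_r$.

Given $\eta$, by \eqref{lowdensity} the proposition applies if $r$ is small and then $\eps$ is small. Let $\bar F_r=r^{-4}\int\zeta_r\bar F\dd z$. As $\eps\to0$,
\begin{equation}\label{blowup}
r^2\fm_\zeta\to\int\zeta_r\dd\fm+\int\zeta_r\,\Theta[\bar F-\bar F_r]\dd z,\qquad r^2\av{(J,K)}\to\int\zeta_r\dd(\bar J,\bar K).
\end{equation}
The integral involving $\Theta$ is $o(m_r)$, by (c). Hence the integrals of $\zeta_r$ against $\fm,\bar J,\bar K$ satisfy \eqref{closure} up to an error $\eta m_r+o(m_r)$. Divide by $\int\zeta_r\dd\mu$, let $r\to0$, and then let $\eta\to0$. By (a), we obtain \eqref{closure} at $z_0$.
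\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{The weak convergence.} Take any subsequence as in Theorem \ref{compact}. By \eqref{conv} at $t=0$, its limit satisfies $\bar F(0)=F(0)$, $\bar J^0(0)=\rho\ini$ and $\bar T^{0\nu}(0)=T^{0\nu}(0)$. By \eqref{SP}, at $t=0$ we have
\[
\mathcal P^0=M\rho\,X_\nu U^\nu-M\rho=0 .
\]
So $\mathcal G(0)=0$, and Theorem \ref{ws} identifies the limit on $(0,t_*)\times\R^3$ as $(F,J,0,T)$. The limit does not depend on the subsequence, so the whole family converges. The uniformity in $t\in[0,t_*]$ follows from the last assertion of Theorem \ref{compact}.

\textbf{The strong convergence.} By \eqref{Fbound}, any weak limit $\ell$ of $|F_\eps-F|$ on $(0,t_*)\times\R^3$ is an $L^2$ function. Let $z_0$ be a Lebesgue point of $\ell$, and pass to the rest frame of $U(z_0)$. This changes the norms of fields and the shapes of balls only by bounded factors.

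The limits $\bar F,\bar J,\fm$ are now known to be continuous functions, and $\fm^{00}-M\bar J^0$ vanishes at $z_0$. Rescale as in Step 3 above. Here $m_r=O(r^4)$, so \eqref{d2} and \eqref{blowup} give
\[
\limsup_{r\to0}\ \limsup_{\eps\to0}\Big(r^{-4}\int\zeta_r|F_\eps-F|\dd z\Big)^2\leq C\eta
\]
for every $\eta>0$. Thus $\ell(z_0)=0$. Hence $\ell=0$, and $F_\eps\to F$ in $L^1_{\mathrm{loc}}$.
\end{proof}

\section{Admissible initial data: Proof of Theorem \ref{data}}\label{s:data}

Fix $\eta\in(0,1)$. We construct data for which \eqref{conv} holds at $t=0$, as $\eps\to0$, up to errors $O(\eta^{1/2})$. The constants in these errors, and the upper limit of the energies, will be bounded independently of $\eta$. A diagonal argument then proves the theorem. In this section $(\rho,u,E,B)$ denotes the initial data, and $v_0\coloneqq\|u\|_\infty<1$.

\textbf{Step 1. One moving particle.} By Lemma \ref{static}, there is a pair of Dirac type with charge $q$ and energy at most $(M+\eta)|q|$. Changing $\Phi$ to $-\Phi$ if necessary, we assume $q>0$. Suppose \eqref{Dirac} holds for $|x|\geq R\geq1$. We rescale the pair to parameter $\eps$, so that its charge is $\eps q$, and regard it as a time-independent field with $A_0=0$. Almost minimality has two consequences.

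First, as in Derrick's argument \cite{Derrick}, pull the pair back by a linear map $I+\tau\mathbf S$, with $|\mathbf S|\leq1$ and $\tau$ small. The charge is unchanged. The energy changes by $\tau\mathbf S_{ij}\int T^{ij}_\eps+O(\tau^2\eps q)$, and by \eqref{mass} this change is at least $-\eta\eps q$. Hence
\begin{equation}\label{Derrick}
\Big|\int T_\eps^{ij}\dd x\Big|\leq C\eta^{1/2}\eps q .
\end{equation}

Second, let $\mathcal R_j=\eps^2D_i\mathcal F_{ij}-[\Phi,D_j\Phi]$, which vanishes for $|x|\geq R\eps$. Put
\[
\|\xi\|^2=\int\eps^2|D\xi|^2+|[\Phi,\xi]|^2\dd x .
\]
Let $|v|\leq1$, and let $\xi$ be smooth and equal to a constant multiple of $\Phi$ near infinity. Replace $A_j$ by $A_j+\tau v_j\xi$. Near infinity this changes neither $\mathcal F$ nor $D\Phi$, so the charge is unchanged. Since $[v_i\xi,v_j\xi]=0$, the energy is a quadratic polynomial in $\tau$. Its linear coefficient is $-\int\langle v_j\mathcal R_j,\xi\rangle$, with no boundary term because $\sE$ is radial at infinity. Its quadratic coefficient is at most $\frac12\|\xi\|^2$. Therefore
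\begin{equation}\label{critical}
\Big|\int\langle v_j\mathcal R_j,\xi\rangle\dd x\Big|\leq(2\eta\eps q)^{1/2}\|\xi\| .
\end{equation}

Now boost this field to a velocity $v$ with $|v|\leq v_0$, and take its Cauchy data at $t=0$. With $\gamma_v=(1-|v|^2)^{-1/2}$, the rest-frame position of the point $(0,x)$ is $\pi_vx=x_\perp+\gamma_vx_\parallel$. For $|x|\geq R\eps$ the data satisfy $|\Phi|=1$, $D\Phi=0$, $\Pi=0$ and $\sF=(E_v,B_v)\Phi$, where
\[
E_v=\frac{\eps q\gamma_v}{4\pi}\frac x{|\pi_vx|^3},\qquad B_v=v\times E_v .
\]
Both fields are divergence free for $x\neq0$. In the rest frame $T_\eps^{0j}=0$, so the transformation law of $T_\eps$ and \eqref{Derrick} give
\begin{equation}\label{fourmom}
\Big(\int T_\eps^{0\nu}\dd x\Big)_\nu=\eps q\big(M\gamma_v(1,v)+O(\eta^{1/2})\big).
\end{equation}
The expression $\eps^2D^\mu\mathcal F_{\mu\nu}-[\Phi,D_\nu\Phi]$ is a covector whose time component vanishes in the rest frame. So for the boosted data, the left-hand side of \eqref{Gauss} equals $\gamma_vv_j\mathcal R_j\circ\pi_v$.

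\textbf{Step 2. The field between the particles.} Since $\rho$ is bounded, we can choose finitely many points $x_i$ such that
\[
\eps q\sum_i\delta_{x_i}\rightharpoonup\rho\quad\text{narrowly},\qquad |x_i-x_k|\geq5d\quad(i\neq k),\qquad d\coloneqq c\,(\eps q)^{1/3}.
\]
For instance, tile $\R^3$ by cubes of side $\eps^{1/6}$, and place $\lfloor(\eps q)^{-1}\int_Q\rho\rfloor$ points of a lattice of spacing $5d$ in each cube $Q$. Let $F_i=(E_i,B_i)$ be the field $(E_v,B_v)$ with $v=u(x_i)$, centered at $x_i$. Let $\chi$ be a smooth nonincreasing function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\chi_i=\chi(|x-x_i|/d)$.

The field $E_i$ is radial and $B_i$ is tangent to spheres. So, away from the points $x_i$,
\[
\Div\sum_i\chi_iB_i=0,\qquad \Div\sum_i\chi_iE_i=-\sigma,\qquad \sigma\coloneqq-\sum_i\nabla\chi_i\cdot E_i\geq0 .
\]
The function $\sigma$ is smooth and bounded uniformly in $\eps$, and it has mass $\eps q$ around each $x_i$. Hence $\sigma\rightharpoonup\rho$ narrowly, with bounds in $L^1\cap L^\infty$. It follows that $\nabla\Delta^{-1}\sigma$ is bounded in $L^\infty$ and converges in $L^2$ to $\nabla\Delta^{-1}\rho$.

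With a standard mollifier $\varphi_\eps$, consider the smooth background field
\[
\big(\varphi_\eps*(E-\nabla\Delta^{-1}\rho)+\nabla\Delta^{-1}\sigma,\ \ \varphi_\eps*B\big).
\]
On $B(x_i,d)$ both components are bounded and divergence free. By Poincar\'e's lemma, each is the curl of a smooth potential $\alpha_i$ with $|\alpha_i|\leq C|x-x_i|$. From each component we subtract $\sum_i\curl\big(\chi(|x-x_i|/2R\eps)\,\alpha_i\big)$, and we call the result $F^\flat$. The sources are unchanged, and the modification takes place on a set whose measure tends to $0$. So $F^\flat$ vanishes on the balls $B(x_i,2R\eps)$, is bounded in $L^\infty$, and converges to $F$ in $L^2$.

Set $(E^\sharp,B^\sharp)=F^\flat+\sum_i\chi_iF_i$. Both components are divergence free away from the points $x_i$, and $(E^\sharp,B^\sharp)=F_i$ on $B(x_i,2R\eps)$.

\textbf{Step 3. Gluing.} Let $\Omega$ be the complement of the closed balls $\overline{B(x_i,R\eps)}$. On $\Omega$, the field $\eps^{-1}E^\sharp$ defines a closed $2$-form. Its period around each ball is $q$, which belongs to $4\pi\mathbb Z$ by \eqref{Dirac}. So this form is the curvature of a connection on a circle bundle over $\Omega$. Equivalently, we obtain an $SU(2)$ connection over $\Omega$ with a parallel unit section $\Phi$ and $\sE=E^\sharp\Phi$. On $\Omega$ we set $\sB=B^\sharp\Phi$ and $\Pi=0$.

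On the shell $R\eps<|x-x_i|<2R\eps$, this connection has the same abelian curvature as the particle of Step 1 with center $x_i$ and velocity $u(x_i)$. The shell is simply connected, so the two sets of data are gauge equivalent there. We use this equivalence to glue in the particle. Every $SU(2)$ bundle over $\R^3$ is trivial, so we obtain smooth Cauchy data on $\R^3$. Their total charge is $4\pi\eps N_\eps=\int\sigma$, which tends to $1$.

As $\eps\to0$ with $\eta$ fixed, we have
\[
\sum_i\|\chi_iF_i\|_{L^1}\leq Cd\to0,\qquad \sum_i\int_{|x-x_i|\geq d}|F_i|^2\dd x\leq\frac{C\eps q}d\to0 .
\]
The balls $B(x_i,R\eps)$ contribute $o(1)$ to the $L^1$ norm of $F_\eps$. Hence $F_\eps\to F$ in $L^1_{\mathrm{loc}}$. In $T_\eps^{0\nu}$, the cross terms between $F^\flat$ and the $\chi_iF_i$ tend to $0$ in $L^1$, and so does the effect of the cutoffs $\chi_i$. By \eqref{fourmom}, the energies are bounded and
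\[
T_\eps^{0\nu}=\Theta^{0\nu}[F]+M\rho U^\nu+O(\eta^{1/2})+o(1)\qquad\text{in }\mathcal D'(\R^3).
\]

\textbf{Step 4. The Gauss constraint.} Let $\Gamma=\eps D_j\sB_j+[\Phi,\Pi]$. It vanishes on $\Omega$, because $\Div B^\sharp=0$ there. Let $\xi\in C_c^\infty(\R^3;\mathfrak{su}(2))$, and let $c_i$ be the mean of $\langle\xi,\Phi\rangle$ over the $i$-th shell. On the bundle of the $i$-th particle alone, define
\[
\xi_i=c_i\Phi+\chi(|x-x_i|/R\eps)\,(\xi-c_i\Phi).
\]
On the shell we have
\[
|\xi-c_i\Phi|^2=|[\Phi,\xi]|^2+|\langle\xi,\Phi\rangle-c_i|^2,\qquad |\nabla\langle\xi,\Phi\rangle|\leq|D\xi| .
\]
Since $R\geq1$, Poincar\'e's inequality gives
\[
\|\xi_i\|^2\leq C\int_{B(x_i,2R\eps)}\eps^2|D\xi|^2+|[\Phi,\xi]|^2\dd x,
\]
with $C$ independent of $R$. Also $\xi_i=\xi$ on $B(x_i,R\eps)$. We apply \eqref{critical} to each $\xi_i$, after the change of variables $\pi_v$, and sum over $i$. There are at most $(\eps q)^{-1}$ particles, so
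\begin{equation}\label{Gaussdefect}
\Big|\int\eps\langle\sB_j,D_j\xi\rangle+\langle\Pi,[\Phi,\xi]\rangle\dd x\Big|=\Big|\int\langle\Gamma,\xi\rangle\dd x\Big|\leq C\eta^{1/2}\|\xi\| .
\end{equation}

Let $\mathcal V$ be the closure in $L^2$ of the pairs $(\eps D\xi,[\Phi,\xi])$ with $\xi\in C_c^\infty$. The constraint \eqref{Gauss} says exactly that $(\sB,\Pi)$ is orthogonal to $\mathcal V$. We subtract from $(\sB,\Pi)$ its orthogonal projection on $\mathcal V$. By \eqref{Gaussdefect}, this projection has norm at most $C\eta^{1/2}$.

By the Kato and Sobolev inequalities, the projection equals $(\eps D\xi,[\Phi,\xi])$ for some $\xi\in L^6\cap H^1_{\mathrm{loc}}$. This $\xi$ solves
\[
\eps^2D_jD_j\xi+[\Phi,[\Phi,\xi]]=\Gamma,
\]
so it is smooth. The corrected data are therefore smooth and satisfy \eqref{Gauss}. The correction changes $T_\eps^{0\nu}$ by $O(\eta^{1/2})$ in $L^1$ and $F_\eps$ by $O(\eta^{1/2})$ in $L^1_{\mathrm{loc}}$, and it leaves the topological charge unchanged. Letting $\eta=\eta(\eps)$ tend to $0$ slowly enough completes the proof. \qed

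\begin{thebibliography}{99}

\bibitem{AB} L.~Almeida and F.~Bethuel. Topological methods for the Ginzburg-Landau equations. \emph{J. Math. Pures Appl.} 77 (1998).

\bibitem{ASR} D.~Ars\'enio and L.~Saint-Raymond. \emph{From the Vlasov-Maxwell-Boltzmann system to incompressible viscous electro-magneto-hydrodynamics}. arXiv:1604.01547.

\bibitem{BP} I.~Ben-Porat. From the Maxwell-Schr\"odinger equation to the Euler-Maxwell equation in the semiclassical limit. arXiv:2610.11199.

\bibitem{BP-rel} I.~Ben-Porat. The relativistic Euler-Poisson equation as a mean-field limit. arXiv:2609.14880.

\bibitem{Brenier} Y.~Brenier. Convergence of the Vlasov-Poisson system to the incompressible Euler equations. \emph{Comm. Partial Differential Equations} 25 (2000).

\bibitem{BDS} Y.~Brenier, C.~De Lellis and L.~Sz\'ekelyhidi Jr. Weak-strong uniqueness for measure-valued solutions. \emph{Comm. Math. Phys.} 305 (2011).

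\bibitem{BG} Y.~Brenier and E.~Grenier. Sticky particles and scalar conservation laws. \emph{SIAM J. Numer. Anal.} 35 (1998).

\bibitem{Derrick} G.~H.~Derrick. Comments on nonlinear wave equations as models for elementary particles. \emph{J. Math. Phys.} 5 (1964).

\bibitem{EMo} D.~M.~Eardley and V.~Moncrief. The global existence of Yang-Mills-Higgs fields in 4-dimensional Minkowski space, I and II. \emph{Comm. Math. Phys.} 83 (1982).

\bibitem{EK} Y.~Elskens and M.~K.-H.~Kiessling. Microscopic foundations of kinetic plasma theory: the relativistic Vlasov-Maxwell equations and their radiation-reaction-corrected generalization. arXiv:1910.11951.

\bibitem{GK} M.~V.~Goganov and L.~V.~Kapitanskii. Global solvability of the Cauchy problem for the Yang-Mills-Higgs equations. \emph{Zap. Nauchn. Sem. LOMI} 147 (1985); English translation in \emph{J. Soviet Math.} 37 (1987).

\bibitem{Golse} F.~Golse. The mean-field limit for a regularized Vlasov-Maxwell dynamics. \emph{Comm. Math. Phys.} 310 (2012).

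\bibitem{GS} S.~Gustafson and I.~M.~Sigal. Effective dynamics of magnetic vortices. \emph{Adv. Math.} 199 (2006).

\bibitem{tHooft} G.~'t~Hooft. Magnetic monopoles in unified gauge theories. \emph{Nuclear Phys. B} 79 (1974).

\bibitem{JT} A.~Jaffe and C.~Taubes. \emph{Vortices and monopoles}. Birkh\"auser, 1980.

\bibitem{Jerrard-balls} R.~L.~Jerrard. Lower bounds for generalized Ginzburg-Landau functionals. \emph{SIAM J. Math. Anal.} 30 (1999).

\bibitem{Jerrard-wave} R.~L.~Jerrard. Vortex dynamics for the Ginzburg-Landau wave equation. \emph{Calc. Var. Partial Differential Equations} 9 (1999).

\bibitem{Jerrard11} R.~L.~Jerrard. Defects in semilinear wave equations and timelike minimal surfaces in Minkowski space. \emph{Anal. PDE} 4 (2011).

\bibitem{Kato} T.~Kato. The Cauchy problem for quasi-linear symmetric hyperbolic systems. \emph{Arch. Rational Mech. Anal.} 58 (1975).

\bibitem{Laue} M.~Laue. Zur Dynamik der Relativit\"atstheorie. \emph{Ann. Phys.} 35 (1911).

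\bibitem{Lazarovici} D.~Lazarovici. A particle approximation for the relativistic Vlasov-Maxwell dynamics. arXiv:1602.07251.

\bibitem{LS} E.~Long and D.~Stuart. Effective dynamics for solitons in the nonlinear Klein-Gordon-Maxwell system and the Lorentz force law. \emph{Rev. Math. Phys.} 21 (2009).

\bibitem{Manton} N.~S.~Manton. The force between 't~Hooft-Polyakov monopoles. \emph{Nuclear Phys. B} 126 (1977).

\bibitem{MS} N.~Manton and P.~Sutcliffe. \emph{Topological solitons}. Cambridge University Press, 2004.

\bibitem{PPS} D.~Parise, A.~Pigati and D.~Stern. Nonabelian Yang-Mills-Higgs and Plateau's problem in codimension three. Preprint, 2025.

\bibitem{Polyakov} A.~M.~Polyakov. Particle spectrum in quantum field theory. \emph{JETP Lett.} 20 (1974).

\bibitem{Salvi} T.~Salvi. Semi-classical limit of the massive Klein-Gordon-Maxwell system toward the relativistic Euler-Maxwell system via an adapted modulated energy method. Preprint, 2025.

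\bibitem{Sandier} E.~Sandier. Lower bounds for the energy of unit vector fields and applications. \emph{J. Funct. Anal.} 152 (1998).

\bibitem{Serfaty17} S.~Serfaty. Mean field limits of the Gross-Pitaevskii and parabolic Ginzburg-Landau equations. \emph{J. Amer. Math. Soc.} 30 (2017).

\bibitem{Serfaty20} S.~Serfaty. Mean field limit for Coulomb-type flows. With an appendix by M.~Duerinckx and S.~Serfaty. \emph{Duke Math. J.} 169 (2020).

\bibitem{Spohn} H.~Spohn. \emph{Dynamics of charged particles and their radiation field}. Cambridge University Press, 2004.

\bibitem{Stuart} D.~Stuart. The geodesic approximation for the Yang-Mills-Higgs equations. \emph{Comm. Math. Phys.} 166 (1994).

\end{thebibliography}
\end{document}
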